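\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\HP}{\mathbb{H}P}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title{Integral cohomology of positively curved manifolds with torus symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a closed simply connected positively curved manifold with an effective isometric $T^6$ action and no integral cohomology in odd degrees has the integral cohomology ring and the Pontrjagin classes of a sphere, a complex projective space, or a quaternionic projective space. In the first two cases this determines the homotopy type, and only finitely many diffeomorphism types occur in each dimension. It follows that the only even dimensional simply connected biquotients admitting such a metric are spheres and projective spaces. In addition, with no topological hypothesis, we compute the $\Z[\frac12]$-cohomology of the fixed point components of isometric $T^{13}$ actions in even dimensions.
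\end{abstract}

\section{Introduction}

A basic problem in positive sectional curvature is to decide how much symmetry forces a closed simply connected manifold to resemble a sphere or a projective space. Wilking \cite{Wi} proved that, in dimension $n\geq 10$, an isometric action by a torus of rank at least $\frac n4+1$ forces the homotopy type of a compact rank one symmetric space. His connectedness lemma produces submanifolds with periodic cohomology, and Kennard \cite{Ke} showed that a short integral period implies rational $4$-periodicity. Kennard, Wiemeler, and Wilking \cite{KWW} turned this into theorems in which the rank does not depend on the dimension. In the form due to Nienhaus \cite{Ni}, every fixed point component of a $T^4$ action is rationally a sphere or a projective space, and so is the manifold itself if it has $T^6$ symmetry and vanishing odd Betti numbers. See \cite{NW} for $T^3$ actions.

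These theorems are rational, and rational cohomology is far from determining a manifold. The difference is already visible among biquotients. DeVito \cite{DeV}, building on Kapovitch and Ziller \cite{KZ}, determined the rationally $4$-periodic biquotients up to a finite ambiguity in each dimension. They include the three families
\begin{equation}\label{families}
\begin{gathered}
SO(2j+1)/(SO(2j-1)\times SO(2)),\qquad \Delta SO(2)\backslash SO(2j+1)/SO(2j-1),\\
\Delta SU(2)\backslash SO(4j+1)/SO(4j-1),
\end{gathered}
\end{equation}
with $j\geq2$. Each has the integral cohomology groups and the rational cohomology ring of a projective space, but a different integral ring. No rational computation of the cohomology can exclude them.

Our main theorem passes from rational to integral cohomology without increasing the rank.

\begin{theorem}\label{main}
Suppose $M^n$ is a closed simply connected positively curved manifold with an effective isometric $T^6$ action, and that $H^{odd}(M;\Z)=0$. Then one of the following occurs.

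(a) $M$ is homeomorphic to $S^n$.

(b) There is a homotopy equivalence $M\rightarrow \CP^{n/2}$ which preserves Pontrjagin classes.

(c) There is a ring isomorphism $H^\ast(M;\Z)\cong H^\ast(\HP^{n/4};\Z)$ which preserves Pontrjagin classes.

In particular, only finitely many diffeomorphism types occur in each dimension.
\end{theorem}

The closest earlier result of constant rank is due to Goertsches and Wiemeler \cite{GW}. They obtain integral conclusions for GKM actions, whose fixed points are isolated, under independence and arithmetic conditions on the weights. Theorem \ref{main} assumes nothing about the fixed point set or the weights.

For biquotients, the topological hypothesis is not needed. The metric in the next theorem need not be related to the biquotient structure.

\begin{theorem}\label{biq}
Suppose $M^n$ is a compact simply connected biquotient of even dimension. If $M$ has a positively curved metric with an effective isometric $T^6$ action, then $M$ is diffeomorphic to $S^n$, $\CP^{n/2}$, or $\HP^{n/4}$.
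\end{theorem}

The same methods refine the fixed point theorem of \cite{KWW} at all odd primes simultaneously, with no hypothesis on the cohomology of $M$.

\begin{theorem}\label{fixed}
Suppose $T^{13}$ acts effectively and isometrically on a closed simply connected positively curved manifold of even dimension. Then every fixed point component has the $\Z[\frac12]$-cohomology ring of a sphere, a complex projective space, or a quaternionic projective space.
\end{theorem}

We are unable to determine the homotopy type in Theorem \ref{main}(c) or to include the prime $2$ in Theorem \ref{fixed}, and we do not treat odd dimensions.

This paper is organized as follows. Section \ref{back} recalls the necessary results on fixed point sets. In Section \ref{actions}, we use disconnected subgroups of the torus to show that the weights and rational characteristic classes agree with those of a linear action. In Section \ref{integral}, we use the connectedness lemma to construct a map from a complex projective space to each fixed point component, and we use complex and quaternionic $K$-theory to show that it has degree one when the component is rationally a complex projective space. Smith theory then gives Theorem \ref{main}. Theorems \ref{biq} and \ref{fixed} are proved in Section \ref{apps}.

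\section{Background}\label{back}

Throughout, $M$ is a closed simply connected positively curved manifold of even dimension, and $T$ is a torus of rank $d\geq 6$ acting effectively and isometrically on $M$. Cohomology is rational unless coefficients are indicated. A manifold is \textit{rationally standard} if it has the rational cohomology ring of a sphere, $\CP^m$, or $\HP^m$.

\subsection{Fixed point sets in positive curvature}

Let $\Lambda=H^2(BT;\Z)$ be the character group of $T$, let $V=\Lambda\otimes\Q$, and let $R=\Sym(V)=H^\ast(BT)$. For a subgroup $L\subseteq V$, we write $T_L$ for the common kernel of the characters in $L\cap\Lambda$ and $M_L$ for the fixed point set of $T_L$. Then $M_L\cap M_{L'}=M_{L\cap L'}$. The \textit{rank} of $L$ is the dimension of its span $\Q L$.

A \textit{fixed component} is a component of $M^T$. The normal bundle of a fixed component $F$ splits into eigenbundles $\nu_w$ indexed by the weights $w$ at $F$. Weights are defined up to sign, and a choice of sign makes $\nu_w$ complex. We write $N(F,L)$ for the component of $M_L$ containing $F$. The normal bundle of $F$ in $N(F,L)$ is the sum of the $\nu_w$ with $w\in L$. Every component of $M_L$ is totally geodesic, even dimensional, and orientable \cite[Section 1]{KWW}. By the theorems of Synge and Berger, it is simply connected and contains a fixed component.

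\begin{theorem}\label{nien}\cite[Theorem A and Corollary D]{Ni}
Suppose $T^r$ acts effectively and isometrically on a closed orientable positively curved manifold $N$ of even dimension. If $r=4$, every fixed point component is rationally standard, so $\chi(N)>0$. If $r=6$ and $H^{odd}(N)=0$, then $N$ is rationally standard.
\end{theorem}

As in \cite{KWW}, the first assertion extends to disconnected groups.

\begin{lemma}\label{std}
If $L$ has rank at most $d-4$, every component of $M_L$ is rationally standard.
\end{lemma}

\begin{proof}
We may assume $L\subseteq\Lambda$. Given a fixed component $F$, choose four weights at $F$ which are linearly independent modulo $\Q L$, and let $L'$ be generated by $L$ and these weights. Then $T_L/T_{L'}$ is a $4$-torus which acts effectively on $N(F,L')$, and $N(F,L)$ is one of its fixed point components.
\end{proof}

\begin{lemma}\label{split}
Suppose $\dim F>0$ and the weights at $F$ lying in a subspace $P$ span a space of dimension at least $2s+1$. Then there are linearly independent weights $w_1,\dots,w_{s+1}\in P$ whose integer span contains no other weight at $F$. Order them by increasing multiplicity, and set $N_I=N(F,\sum_{i\in I}\Z w_i)$. If $I\subseteq\{1,\dots,s\}$ and $i\leq s$ is not in $I$, then the inclusion $N_I\rightarrow N_{I\cup\{i\}}$ is $(\dim N_I)$-connected.
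\end{lemma}

\begin{proof}
The first assertion is the corollary to the $S^1$-splitting theorem \cite[Theorem E]{KWW}, applied to the weights lying in the integer span of $2s+1$ independent ones. For the second, $N_{I\cup\{i\}}$ and $N_{I\cup\{s+1\}}$ meet transversally along $N_I$ in $N_{I\cup\{i,s+1\}}$, and the dimension of the former is not the larger. By the connectedness lemma \cite[Theorem 2.1]{Wi}, the inclusion of their intersection into $N_{I\cup\{i\}}$ is $(\dim N_I)$-connected. In particular, the intersection is connected, so it equals $N_I$.
\end{proof}

\subsection{Torus actions on rational projective spaces}

We call a component $N$ of some $M_L$ \textit{complex}, respectively \textit{quaternionic}, if it has the rational cohomology ring of $\CP^m$, respectively $\HP^m$, with $m\geq1$. A \textit{generator} of $N$ is an equivariant class $g$ which lifts a generator of this ring. Its \textit{value} $g_F\in R$ at a fixed component $F$ is its restriction to a point of $F$.

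We recall some classical facts \cite[Chapter VII]{Br}, \cite[Chapter VI]{Hs}. The values are distinct, and
$$H^\ast_T(N)=R[g]\Big/\prod_{F\subseteq N}(g-g_F)^{\chi(F)}.$$
Restriction to the fixed point set is injective, and it becomes an isomorphism when the non-zero elements of $R$ are inverted. Each fixed component is a point, complex, or quaternionic, and the last case does not occur if $N$ is complex. Applying this to subtori and to quotient tori gives the following, where $P\subseteq V$ is a subspace.

\

(A) Two fixed components lie in the same component of $N\cap M_P$ iff their values agree modulo $P$.

(B) Each component $Y$ of $N\cap M_P$ is a point, complex, or quaternionic. If $N$ is quaternionic and $Y$ is complex, with a generator $\zeta$ whose values lie in $P$, then $g|_Y=\lambda\zeta^2+\mu\zeta+q$ with $\lambda\in\Q$, $q\in R$, and $\mu\in V\setminus P$.

(C) If $F\subseteq N\subseteq M_L$, then $g-g_F$ is pulled back from $T/T_L$. Hence its restrictions to fixed components have coefficients in $\Sym(\Q L)$.

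\

We say that a line $P\subseteq V$ \textit{joins} two distinct fixed components in $N$ if they lie in the same component of $N\cap M_P$. If $N\subseteq M_L$, such a line is contained in $\Q L$. If $N$ is complex, then by (A) exactly one line joins them, namely the span of the difference of their values. Since triangles with parallel sides are homothetic, we obtain the following.

\

(D) Suppose $N$ is complex, its fixed components are labelled by a non-collinear set of points $x\in V$, and $\Q(x-x')$ joins the components labelled $x$ and $x'$ in $N$. Then $N$ has a generator whose values are the labels.

\

Finally, suppose $M$ is complex or quaternionic with generator $g$, and let $N$ be a component of $M_L$ of positive dimension, where $L$ has rank at most $2$. By Lemma \ref{std}, $N$ is rationally standard. It contains two fixed components or one of positive dimension, so $g|_N\notin R$. Therefore $N$ is complex or quaternionic, and it is complex if $M$ is. If $N$ is quaternionic, then $g|_N$ is a generator, so a line joins two fixed components in $N$ iff it joins them in $M$.

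\section{Classification of actions}\label{actions}

In this section, we assume that $M$ is complex or quaternionic, and we show that the action has the rational invariants of a linear action.

\subsection{The values of a generator}

If $M$ is complex, choose a generator $z$ and let $B\subseteq V$ be its set of values. Write $F_b$ for the fixed component with value $b$, and write $z|_{F_b}=b+z_b$ with $z_b\in H^2(F_b)$. The differences of elements of $B$ span $V$. Indeed, if $P$ is their span, then $N(F_b,P)$ is complex and has the same Euler characteristic as $M$, so it equals $M$.

The quaternionic analogue goes back to Hsiang and Su \cite{HS}. We include a proof, which is short in large rank.

\begin{proposition}\label{squares}
Suppose $M$ is quaternionic. Then there is a generator $u$ and a finite set $B=-B$, spanning a subspace of $V$ of dimension at least $5$, such that the values of $u$ are the $b^2$ with $b\in B$. Write $F_b=F_{-b}$ for the fixed component with value $b^2$.

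(1) If $b\neq0$, then $H^\ast(F_b)$ is generated by a class $z_b\in H^2(F_b)$ with $u|_{F_b}=(b+z_b)^2$. If $0\in B$, then $u_0=u|_{F_0}$ lies in $H^4(F_0)$ and generates $H^\ast(F_0)$.

(2) Suppose $b_1,\dots,b_j\in B$ are linearly independent, $j\geq3$, and $P$ is spanned by their differences. Then $X=N(F_{b_1},P)$ is complex, its fixed components are the $F_x$ with $x\in B\cap(b_1+P)$, and it has a generator $z$ with $z|_{F_x}=x+z_x$.
\end{proposition}

\begin{proof}
Let $q_0=0,q_1,\dots$ be the values of a generator $u$. The equivariant Poincar\'e dual of the $i$th fixed component is a polynomial in $u$. It vanishes at $q_j$ for $j\neq i$, and its value at $q_i$ is a product of weights. Hence each $q_i-q_j$ is a product of two elements of $V$. Let $E$ be the span of all these factors.

We claim that $\dim E\geq d-1$. By (A), one component $Y$ of $M_E$ contains every fixed component, so $\chi(Y)=\chi(M)$. If $Y=M$, then $E=V$. Otherwise $Y$ is complex, and we take $\mu$ as in (B). The component of $M_{E+\Q\mu}$ containing $Y$ has the same Euler characteristic, so it is $Y$ or $M$. By (B) it is not $Y$, so $E+\Q\mu=V$.

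Next, the $q_j$ have no common linear factor $a$. If they did, the same argument would give a complex component of $M_{\Q a}$ containing every fixed component, and (B) would give $E\subseteq\Q a+\Q\mu$.

For $j\geq1$, let $P_j$ be the span of the factors of $q_j$. If $P_i\cap P_j=0$, then the quadratic form $q_i-q_j$ has rank $\dim P_i+\dim P_j$, so both spaces are lines. Suppose some $P_j$ is a plane. Then any two of the planes meet, and each of the lines lies in every plane. Since $\dim E\geq4$, the planes have a common line $\Q a$, and every line $P_i$ equals $\Q a$. Each $q_j$ of rank $2$ has the form $ac_j$ or $\alpha_ja^2+\gamma_jc_j^2$, with $c_j\in V$ and $\alpha_j,\gamma_j\in\Q^\times$. For distinct planes $P_i$ and $P_j$, the difference $q_i-q_j$ has rank at most $2$ only if both have the first form, or both have the second form with $\alpha_i=\alpha_j$. As there is no common factor, all have the second form with the same $\alpha$, and we replace $u$ by $u-\alpha a^2$.

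Thus, in all cases, we may assume every value has the form $\gamma_jc_j^2$. If $c_i$ and $c_j$ are independent, then $\gamma_i/\gamma_j$ is a square because $q_i-q_j$ factors. After rescaling $u$, all values are squares, and $B$ spans a space containing $E$.

We now prove (2). The fixed components of $X$ are given by (A). By (C), $X$ is not quaternionic, since $b_1^2-b_2^2\notin\Sym(P)$. The only lines joining $F_x$ and $F_{x'}$ in $M$ are $\Q(x\pm x')$, and $x+x'\notin P$. So (D) gives a generator $z$ with values $x$. Write $u|_X=\lambda z^2+\mu z+q$. Comparing values gives $\mu=(1-\lambda)(x+x')$ for all $x\neq x'$, and hence $u|_X=z^2$. This proves (2), and (1) for $b\neq0$. The class $z_x$ does not depend on $X$, since it is determined by the term $2xz_x$ of $u|_{F_x}$.

Finally, suppose $0\in B$, and let $Y=N(F_0,\Q b)$ for a non-zero $b\in B$. If $Y$ were complex, we could take $\zeta$ in (B) with value $0$ at $F_0$ and $b$ at $F_b$, and comparing values would give $\mu\in\Q b$. So $Y$ is quaternionic. By (C), the part of $u|_{F_0}$ in $V\otimes H^2(F_0)$ has coefficients in $\Q b$. Since $b$ is arbitrary, this part vanishes, and (B) shows that $F_0$ is not complex.
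\end{proof}

In both cases, we set $k(b)=\chi(F_b)$ for $b\in B$, except that $k(0)=2\chi(F_0)$ in the quaternionic case. We set $k(x)=0$ for $x\notin B$.

\subsection{The weights}

\begin{proposition}\label{weights}
After rescaling the generator, the following hold for each $b\in B$.

(1) If $L$ has rank one, the fixed components of $N(F_b,L)$ are the $F_x$ with $x\in B\cap(b+L)$.

(2) The weights at $F_b$ are the $b-x$ with $x\in B\setminus\{b\}$. Each $x$ contributes multiplicity $k(x)$, except that $x=-b$ contributes $k(b)-1$ in the quaternionic case.

(3) If $M$ is quaternionic, $L$ has rank one, and $2b\notin L$, then there is a class $z\in H^2_T(N(F_b,L))$ with $z|_{F_x}=x+z_x$ for all $x\in B\cap(b+L)$.
\end{proposition}

\begin{proof}
Call a subset of $B$ \textit{independent} if it is affinely independent in the complex case, or linearly independent in the quaternionic case. For an independent pair $b,b'$, let $C(b,b')$ be the set of positive rationals $c$ for which $F_b$ and $F_{b'}$ lie in one component of $M_{\Z(b-b')/c}$. This set is non-empty by (A), and it is closed under multiplication by positive integers. If $c\in C(b,b')$, then $\Z(b-b')/c$ contains a weight at $F_b$. Hence all of these sets lie in one cyclic subgroup of $\Q$, and their union has a least element $c_0$.

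Suppose $b,b',b''$ are independent, $c\in C(b,b'')$, and $c'\in C(b',b'')$. The three fixed components lie in one component $N$ of $M_L$, where
$$L=\Z(b-b'')/c+\Z(b'-b'')/c'.$$
Some line in $\Q L$ joins $F_b$ and $F_{b'}$ in $N$. It must be $\Q(b-b')$, since $b+b'\notin\Q L$ in the quaternionic case. Now $L\cap\Q(b-b')=\Z(b-b')/\gcd(c,c')$, where $\gcd(c,c')$ is the positive generator of $\Z c+\Z c'$. Therefore
$$\gcd(c,c')\in C(b,b').$$
If $c=c_0$, then $\gcd(c,c')=c_0$ by minimality. Permuting the three points, we find that if one of their three sets contains $c_0$, then all three consist of the positive multiples of $c_0$. Any two independent pairs are linked by a chain of independent triples in which consecutive triples share a pair. So this holds for every independent pair. We rescale so that $c_0=1$. Then, for every independent pair and every $L$,
\begin{equation}\label{edge}
F_b\text{ and }F_{b'}\text{ lie in one component of }M_{L\cap\Q(b-b')}\iff b-b'\in L.
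\end{equation}

The weights at $F_b$ are determined by the number of them which lie in each cyclic group $\Z v$, and this number is half the codimension of $F_b$ in $N=N(F_b,\Z v)$. Suppose first that $M$ is complex, or that $M$ is quaternionic with $b\neq0$ and $v\notin\Q b$. Then (1) follows from (A) and \eqref{edge}. Further, $N$ is not quaternionic. In the second case this follows from (C), because $u-b^2$ has value $(x-b)(x+b)$ at $F_x$ and contains the term $2bz_b$ on $F_b$. So the number of weights in $\Z v$ is $\chi(N)-k(b)$, as (2) requires. Assertion (3) follows from Proposition \ref{squares}(2). This completes the complex case.

\

We now assume $M$ is quaternionic. Let $b,b'$ be independent and let $L$ have rank at most $2$. By \eqref{edge} and the discussion at the end of Section \ref{back},

\

$(\ast)$ $F_b$ and $F_{b'}$ lie in one component of $M_L$ iff $b-b'\in L$ or $b+b'\in L$, and this component is quaternionic iff both hold.

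\

We claim that, if $0\in B$, then $F_0$ and $F_b$ lie in one component of $M_L$ iff $b\in L$. Only $\Q b$ can join them, so the question depends only on $L\cap\Q b$. Thus we must show that $C(b,0)$, defined as above, is the set of positive integers. Let $c\in C(b,0)$ and put $c_1=\gcd(c,1)$. The group $\Z b/c+\Z(b-b')$ meets $\Q b'$ in $\Z b'/c_1$, so $c_1\in C(b',0)$. Exchanging $b$ and $b'$ gives $c_1\in C(b,0)$. Applying $(\ast)$ to $\Z b/c_1+\Z b'/c_1$ shows that $c_1$ is an integer. So $c_1=1$ and $c$ is an integer, proving the claim.

Suppose $b\neq0$ and $v\in\Q b$. Choose $b'$ independent of $b$, and put $L'=\Z v+\Z(b-b')$ and $N'=N(F_b,L')$. Every non-zero $x\in B$ is independent of $b$ or of $b'$. By $(\ast)$ and the claim, the fixed components of $N'$ are the $F_x$ with $x\in b+L'$, and $N'$ is quaternionic iff $2b\in L'$. Thus the dimension of $N'$, and hence the number of weights in $L'$, is as (2) requires. Subtracting the weights outside $\Q b$, which are known, gives the correct number in $L'\cap\Q b=\Z v$. For $x\in\Q b$, only $\Q b$ can join $F_b$ and $F_x$, so we also obtain (1).

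For (3), assume in addition that $2b\notin\Z v$ and $N\neq F_b$. Then $N'$ is complex and $B\cap(b+L')$ is not collinear. For distinct $x,x'$ in this set, $\Q(x-x')$ joins $F_x$ and $F_{x'}$ in $N'$. This follows from \eqref{edge} if they are independent, and otherwise there is no other candidate. So (D) gives a generator $z$ of $N'$ with values $x$. For $x\in B\cap(b+\Z v)$, its restriction to $N(F_x,\Z(x-b'))$ agrees with that of the generator in Proposition \ref{squares}(2), since they have the same values. Hence $z|_{F_x}=x+z_x$.

Finally, let $b=0$. Then (1) is the claim above. If $N$ contains some $F_x$ with $x\neq0$, its dimension can be read off at $F_x$. Otherwise $\chi(N)=\chi(F_0)$, which forces $N=F_0$ since $F_0$ is not complex. In either case (2) follows.
\end{proof}

\subsection{Characteristic classes}

From now on, $X$ denotes $M$ in the complex case. In the quaternionic case, $B$ spans $V$ by Proposition \ref{weights}, and $X$ denotes any of the submanifolds of Proposition \ref{squares}(2) with $j=d$. Every $F_b$ with $b\neq0$ lies in one of them. In both cases, $X$ is complex with generator $z$, and its weights at each fixed component span a space of dimension at least $5$. We let $B_X$ denote the set of values of $z$.

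\begin{proposition}\label{classes}
Let $m=\chi(M)-1$. Let $W$ be a fixed component of $X$, or a component of $X\cap M_L$ with $L$ of rank one.

(1) If $b\in B_X$ and $w$ is a weight of $X$ at $F_b$, then $c(\nu_w)=(1+z_b)^{k(b-w)}(1-z_b)^{k(b+w)}$.

(2) We have $p(W)=(1+z^2)^{\chi(W)}$. Further, $p(M)=(1+z^2)^{m+1}$ in the complex case and $p(M)=(1+u)^{2m+2}(1+4u)^{-1}$ in the quaternionic case.

(3) Let $D$ be the absolute value of $z^m[M]$, respectively $u^m[M]$. Then $z^{\chi(W)-1}[W]=\pm D$. If $M$ is quaternionic and $0\in B$, then $u_0^{\chi(F_0)-1}[F_0]=\pm D$.
\end{proposition}

\begin{proof}
The equivariant Poincar\'e dual of $F_b$ in $N(F_b,\Z w)$ vanishes on the other fixed components. By its degree, it is a rational multiple of $\prod(z-x)^{k(x)}$, the product being over $x\in b+\Z w$ with $x\neq b$. Its restriction to $F_b$ is the product of the equivariant Euler classes of the $\nu_{jw}$ with $j\geq1$. These are not zero divisors, so downward induction on divisibility shows that $\nu_w$ has equivariant Euler class $(w+z_b)^{k(b-w)}(w-z_b)^{k(b+w)}$. This gives (1). The same argument with $u$ shows that $c(\nu_w)=(1-u_0)^{k(w)}$ on $F_0$ in the quaternionic case.

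For (2), we use the following observation. Suppose $N\subseteq X$ is complex with at least two fixed components, and $\xi\in H^{2i}_T(N)$, with $i>0$, restricts into the non-equivariant cohomology $H^{2i}(F_x)$ for every $F_x\subseteq N$. Then $\xi=0$. Indeed, if $\xi|_{F_b}=\lambda z_b^i\neq0$, then $i<k(b)$. Restriction to $F_b$ is injective in this degree, so $\xi=\lambda(z-b)^i$, which has a non-zero value at every other fixed component.

Let $N$ be $X$, or let $N=W$ if $W$ is not a fixed component. By (1), the observation applies to each homogeneous part of
$$\ch_T(TN\otimes\C)+2-\sum_{x\in B_X,\ F_x\subseteq N}k(x)(e^{z-x}+e^{x-z}).$$
So this class vanishes, which determines $p(N)$ and each $p(F_x)$.

If $M$ is quaternionic, consider
$$\xi=\ch_T(TM\otimes\C)+(e^z+e^{-z})^2-\sum_{x\in B}k(x)(e^{z-x}+e^{x-z}),$$
where the terms involving $z$ form a power series in $u=z^2$. For $b\neq0$, every weight outside $\Q b$ is a weight of some $X$, so its contribution to $\xi|_{F_b}$ cancels by (1). By Proposition \ref{weights}(2), it follows that
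$$\xi|_{F_b}=\sum_{\rho\in\Q}e^{\rho(b+z_b)}g_{b,\rho}\qquad\text{with }g_{b,\rho}\in H^{>0}(F_b).$$
Choose $b'$ independent of $b$, and put $P=\Q(b-b')$ and $N=N(F_b,P)$. The torus $T_P$ acts trivially on $N$, so both $TM|_N\otimes\C$ and the remaining terms of $\xi|_N$ decompose according to characters of $T_P$. The part of $\xi|_N$ belonging to $\rho b$, multiplied by $e^{-\rho z}$, restricts to $g_{x,\rho}$ on $F_x$ for each $x\in B\cap(b+P)$. The observation gives $g_{b,\rho}=0$. If $0\in B$, then $\xi|_{F_0}\in H^{>0}(F_0)$. A non-zero homogeneous part $\lambda u_0^i$ would, as before, be the restriction of a homogeneous part $\lambda u^i$ of $\xi$, which does not vanish on $F_b$. Thus $\xi=0$, proving (2).

For (3), let $g$ be the generator of $M$ and let $F$ be a fixed component. The class
$$(g-g_F)^{\chi(F)-1}\prod_{F'\neq F}(g-g_{F'})^{\chi(F')}$$
lifts $g^m$ and vanishes on each $F'\neq F$. By Proposition \ref{weights}(2), its restriction to $F$ is, up to sign, the product of the weights with $z_b^{\chi(F)-1}$, or with $u_0^{\chi(F)-1}$. The localization formula now gives (3) for fixed components. The same computation in $W$ completes the proof.
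\end{proof}

\section{Integral classification}\label{integral}

We continue to assume that $M$ is complex or quaternionic. We first show that $z_b$ and $u_0$ are integral classes and that $D=1$. We then pass from the fixed components to $M$.

\subsection{Maps from complex projective spaces}

Let $t$ denote the standard generator of $H^2(\CP^r;\Z)$. Nienhaus and Wulle \cite{NW} lift rational cohomology classes across a highly connected inclusion of Borel constructions and evaluate them on another fixed component. We apply this idea to maps.

\begin{lemma}\label{maps}
Suppose $F_b\subseteq X$ has positive dimension, and apply Lemma \ref{split} with $s=2$ to the weights of $X$ at $F_b$. If $W^{2r}$ is $F_b$ or $N_{\{1\}}$, there is a map $f:\CP^r\rightarrow W$ with $f^\ast z=t$. Similarly, if $M$ is quaternionic and $F_0$ has dimension $2r>0$, there is a map $f:\CP^r\rightarrow F_0$ with $f^\ast u_0=t^2$.
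\end{lemma}

\begin{proof}
By Lemma \ref{split}, we have $W=N(F_b,L)$ and a $2r$-connected inclusion $W\rightarrow W'=N(F_b,L')$, where $L'=L\oplus\Z w$ for a weight $w$. Choose the sign of $w$ so that $b+w\in B$. The circle $\Gamma=T_L/T_{L'}$ acts on $W'$ and fixes $W$, and $w$ generates $H^2(B\Gamma;\Z)$. The map of Borel constructions $W\times B\Gamma\rightarrow W'_\Gamma$ is $2r$-connected. A point of $F_{b+w}\subseteq W'$ gives a map $B\Gamma\rightarrow W'_\Gamma$. Its restriction to the $2r$-skeleton $\CP^r$ lifts, up to homotopy, to $W\times B\Gamma$. Let $f$ be the first coordinate of the lift.

Let $\hat z\in H^2_\Gamma(W')$ be the lift of the non-equivariant class $z$ which vanishes at a point of $F_b$. It restricts to $z\otimes1$ on $W\times B\Gamma$. It agrees with $z-b$ in $T_L$-equivariant cohomology, so its value at $F_{b+w}$ is $w$. Therefore $f^\ast z=t$. For $F_0$, use the weights of $M$ and the class $u$, which is pulled back from $\Gamma$ by (C), restricts to $u_0\otimes 1$, and has value $w^2$ at $F_w$.
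\end{proof}

By Proposition \ref{classes}(3), the maps to $W$ have degree $\pm1/D$, and $D=1$ if some fixed component is a point. So $\delta=1/D$ is a positive integer.

The next proposition involves neither curvature nor symmetry. The use of spin$^c$ indices in this setting goes back to Petrie \cite{Pe}, and the invariant in the last step is essentially the $\alpha$-invariant of Atiyah and Rees \cite{AR}.

\begin{proposition}\label{index}
Suppose $W^{2r}$ is a closed simply connected manifold with $H^\ast(W)=\Q[z]/z^k$ and $p(W)=(1+z^2)^k$, where $k=r+1\geq2$. Suppose $f:\CP^r\rightarrow W$ has degree $\pm\delta$ and $f^\ast z=t$. Let $c$ be the positive integer for which $cz$ generates $H^2(W;\Z)$.

(a) An odd prime $p$ divides $\delta$ iff it divides $c$, and in this case $p$ does not divide $k$.

(b) Suppose $H^\ast(W;\Z)$ is torsion free and $\delta$ is a power of $2$. Then $c$ divides $\delta$. If $\delta>1$, then $c$ is even and $k\equiv2\pmod4$. If $c=2$, then $k=\delta=2$.
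\end{proposition}

\begin{proof}
Write $K_0=K(\CP^r)=\Z[\eta]/(\eta-1)^k$, where $\ch\eta=e^t$. Let $K=f^\ast K(W)$. This is a subring of $K_0$ which is closed under exterior powers and contains $\eta^c$. Let $\tau(\alpha)=\int\ch(\alpha)\operatorname{Td}(\CP^r)$, so that $\tau(\eta^s)=\binom{s+r}{r}$. We use the same notation for rational $s$.

Suppose $W$ has a spin$^c$ structure with first Chern class $\gamma z$, and put $h=(\gamma-k)/2$. Then $f^\ast(e^{\gamma z/2}\hat A(W))=e^{ht}\operatorname{Td}(\CP^r)$. The integrality theorem \cite{AH1} gives
\begin{equation}\label{int}
\tau(\alpha\eta^h)\in\delta\Z\qquad\text{for all }\alpha\in K.
\end{equation}
Taking $\alpha=1$ shows that $h$ is an integer. The differentiable Riemann--Roch theorem \cite{AH1} gives $f^\ast f_!(\beta)=\pm\delta\eta^{-h}\beta$, since $f^\ast f_\ast=\pm\delta$ in rational cohomology. Hence
\begin{equation}\label{cond}
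\delta K_0\subseteq K.
\end{equation}
After inverting $2$, every oriented manifold is $K$-oriented with Todd class $\hat A$. So \eqref{int} and \eqref{cond} hold for every $W$ after inverting $2$, with $h=-k/2$.

We prove (a). We have $\delta'K_0\subseteq K$, where $\delta'$ is $\delta$ times a power of $2$. Taking the first Chern class of $\delta'\eta$ shows that $c$ divides $\delta'$. Now suppose $p$ divides $\delta$. For all integers $i$ and $j$, the ring $K$ contains
$$\lambda^p(\delta'\eta^i)\,\eta^{cj}=\binom{\delta'}{p}\eta^{pi+cj}.$$
If $p$ divides $k$, or if $p$ does not divide $c$, we can make $s=pi+cj-k/2$ divisible in $\Z[\frac12]$ by as large a power of $p$ as we like. Then $\tau(\eta^s)\equiv1\pmod p$. This contradicts \eqref{int}, since $\binom{\delta'}{p}$ contains one fewer factor of $p$ than $\delta$.

\

We now prove (b). Here $H^3(W;\Z)=0$, so $W$ is spin$^c$. Further, $\gamma$ is a multiple of $c$, and $h$ can be changed by any multiple of $c$. By \eqref{cond}, $c$ divides $\delta$. Assume $\delta>1$. If $h$ were even, then $\lambda^2(\delta\eta^{-h/2})=\binom{\delta}{2}\eta^{-h}$ would violate \eqref{int}. So $h$ is odd for every spin$^c$ structure, and $c$ is even. If $4$ divides $c$, then $k=\gamma-2h\equiv2\pmod4$, as desired.

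So assume $c=2$. We may take $h=1$, and then \eqref{int} with $\alpha=1$ shows that $\delta$ divides $k$. It remains to derive a contradiction from $k\geq4$.

Since $\delta$ divides $\binom ki$ for odd $i$, the polynomial $(\eta-1)^k$ is congruent modulo $\delta$ to a polynomial in $\eta^2$. Hence $K_0/\delta K_0=A\oplus\eta A$, where $A$ is the image of $\Z[\eta^2]$. The pairing $\tau(\alpha\beta\eta)$ is perfect on $K_0/\delta K_0$, so the annihilator of $A$ has the same order as $A$. By \eqref{int}, this annihilator contains $K/\delta K_0$, which contains $A$. Therefore
\begin{equation}\label{ring}
K=\Z[\eta^2]+\delta K_0.
\end{equation}
Put $y=\eta-1$, so that $\eta^2-1=2y+y^2$. As $W$ has torsion free cohomology, its integral classes are exactly the leading terms of Chern characters \cite{AH2}. So $\lambda z^i$ is integral iff $K$ contains an element with lowest order term $\lambda y^i$.

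Suppose $8$ divides $\delta$. By \eqref{ring}, an element of $K$ with no constant or linear term has $y^2$ coefficient divisible by $4$. So $(2z)^2$ generates $H^4(W;\Z)$. Since $\gamma=k+2\equiv2\pmod4$, the class $w_2(W)$ is the reduction of $2z$, and thus $w_2(W)^2\neq0$. But $w_2(W)^2$ is the reduction of $p_1(W)=\frac k4(2z)^2$, which is even. This is a contradiction.

So $\delta$ divides $4$, and $K$ contains $4y-(2y+y^2)=2y-y^2$. Choose $\alpha\in\widetilde K(W)$ with this image, and note that $\ch_2(\alpha)=0$. Modulo $2$, every element of $K$ is a polynomial in $y^2$, so $f$ has even degree on $H^6$. Replace $W$ by a complex with one cell in each even dimension, with skeleta $W_i$, and assume $f$ is cellular.

Let $\mathsf q:K\rightarrow KSp$ denote quaternionification. The group $\widetilde{KSp}(W_4)\cong\Z$ is detected by $\ch_2$ of the underlying complex bundle, so $\mathsf q(\alpha)$ vanishes on $W_4$. Hence its restriction to $W_6$ is pulled back from $\widetilde{KSp}(W_6/W_4)=\pi_6(BSp)=\Z/2$. As $f$ has even degree on the $6$-cell, we obtain
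$$\mathsf q(2y-y^2)=0\qquad\text{in }KSp(\CP^3).$$
On the other hand, $\mathsf q(\overline y)=\mathsf q(y)$ and $\overline y=-y+y^2-y^3$ on $\CP^3$, so $\mathsf q(2y-y^2)=-\mathsf q(y^3)$. The class $y^3$ is the pull back of a generator of $\widetilde K(S^6)$, and $\pi_6(BU)\rightarrow\pi_6(BSp)$ is onto. Moreover, $\widetilde{KSp}(S^6)$ injects into $\widetilde{KSp}(\CP^3)$, because $\CP^3/\CP^1\simeq S^4\vee S^6$ and $\pi_3(BSp)=0$. Thus $\mathsf q(y^3)\neq0$, the desired contradiction.
\end{proof}

\subsection{The fixed components}

\begin{proposition}\label{comp}
The integer $\delta$ is a power of $2$, and each of the classes $z_b$ and $u_0$ is the image of a class with coefficients in $\Z[\frac12]$. If $H^{odd}(M;\Z)=0$, then $\delta=1$ and these classes are integral.
\end{proposition}

\begin{proof}
Suppose $\delta>1$. Then no fixed component is a point, and Proposition \ref{index} applies to $F_x$ for each $x\in B_X$. Write $c_x$ for the corresponding integer $c$. Let $b$ be a vertex of the convex hull of $B_X$. For any other $x\in B_X$, we have $2b-x\notin B$, so $c_1(\nu_{b-x})=k(x)z_b$ by Proposition \ref{classes}(1). Hence
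\begin{equation}\label{div}
c_b\text{ divides }k(x)\text{ for all }x\in B_X\setminus\{b\}.
\end{equation}
An odd prime dividing $\delta$ would divide $c_b$ but not $k(x)$, by Proposition \ref{index}(a). So $\delta$ is a power of $2$.

Now assume $H^{odd}(M;\Z)=0$. Then $M$ has no odd degree cohomology over any field. By Smith theory, the same holds for the fixed components, so their integral cohomology is torsion free. If $\delta>1$, Proposition \ref{index}(b) gives $k(x)\equiv2\pmod4$ for all $x\in B_X$. By \eqref{div}, $c_b=2$, so $\delta=2$. It follows that $c_x=2$, and hence $k(x)=2$, for all $x\in B_X$.

In particular, $F_b=S^2$, and every weight of $X$ at $F_b$ has multiplicity $2$. The manifold $W=N_{\{1\}}$ of Lemma \ref{maps} is therefore a simply connected rational $\CP^3$. The inclusion $F_b\rightarrow W$ is $2$-connected, so $H_2(W;\Z)\cong\Z$, and $W$ has torsion free cohomology by Poincar\'e duality. Proposition \ref{index}(b) now applies to $W$ with $k=4$ and $\delta=2$, a contradiction. So $\delta=1$.

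The assertions about $z_b$ follow from Proposition \ref{index}. Suppose $F_0$ is quaternionic of dimension $4\ell$. By Lemma \ref{maps}, every integral class in $H^{4\ell-4}(F_0)$ is an integer multiple of $u_0^{\ell-1}$. So the pairing of $u_0$ with such a class lies in $\frac1\delta\Z$, and the assertions about $u_0$ follow from Poincar\'e duality.
\end{proof}

\subsection{From the fixed components to $M$}

\begin{proposition}\label{global}
If $H^{odd}(M;\Z)=0$, then the non-equivariant class $z$, respectively $u$, is integral.
\end{proposition}

\begin{proof}
Fix a prime $p$, and call a class \textit{$p$-integral} if it comes from cohomology with coefficients in $\Z_{(p)}$. Consider a subgroup $L\subseteq\Lambda$ for which the torsion of $\Lambda/L$ is a $p$-group. Then $T_L$ is the product of a torus and a $p$-group, so Smith theory gives
$$\dim H^\ast(M_L;\F_p)\leq\dim H^\ast(M;\F_p)=\chi(M)=\chi(M_L).$$
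Thus $H^{odd}(M_L;\F_p)=0$. Put $N=N(F_b,L)$ and $T'=T/T_L$, a torus with character group $L$. Then $H^\ast_{T'}(N;\Z_{(p)})$ is free over $H^\ast(BT';\Z_{(p)})$.

By the Chang--Skjelbred lemma \cite{CS}, a rational equivariant class on $N^T$ extends to $N$ iff it extends to $N\cap M_P$ for every line $P$. In degree zero, this and Proposition \ref{weights}(1) show that the fixed components of $N$ are the $F_x$ with $x\in B\cap(b+L)$. We define $\alpha(L,b)\in H^\ast_T(N)$ as follows. If $M$ is quaternionic and $2b\in L$, it is the restriction of $u-b^2$. Otherwise, it is the class which restricts to $x-b+z_x$ on each such $F_x$. In the complex case this is $z-b$, and in the quaternionic case it exists by the Chang--Skjelbred lemma and Proposition \ref{weights}(3). The restrictions of $\alpha(L,b)$ to the fixed components have coefficients in $\Sym(\Q L)$. Since $T\rightarrow T'$ splits rationally, $\alpha(L,b)$ lies in $H^\ast_{T'}(N)$.

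We show by induction on $\dim N$ that $\alpha(L,b)$ is $p$-integral in $H^\ast_{T'}(N)$. The case $L=\Lambda$, for all $p$, is the proposition. If $N=F_b$, the class is $z_b$, $u_0$, or $0$, so Proposition \ref{comp} applies.

Suppose $N\neq F_b$, and let $E$ be the span of the weights of $N$ at $F_b$. Replace $L$ by $p^j(L\cap E)$, where $j$ is maximal such that this group contains those weights. This does not change $N$. In the quaternionic case it also preserves the condition $2b\in L$. Indeed, if $0\neq2b\in L$, then by Proposition \ref{weights}(2) the weights of $N$ include $2b$ or a pair $b\pm x$. So the class is unchanged, and it suffices to treat the new $L$.

Now every component $N(F_{b'},pL)$ of $N\cap M_{pL}$, with $b'\in b+L$, has smaller dimension than $N$. Put $\alpha'=\alpha(pL,b')$. Comparing on fixed components, we see that the restriction of $\alpha(L,b)$ to this component is
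$$\alpha'+(b'-b),\qquad \alpha'+(b'^2-b^2),\qquad\text{or}\qquad \alpha'^2+2b'\alpha'+(b'^2-b^2),$$
according to the degrees of the two classes. Here $b'-b\in L$, and in the last two cases $2b'$ and $b'+b$ also lie in $L$. By induction, the restriction is $p$-integral.

Finally, the map $H^\ast_{T'}(N;\F_p)\rightarrow H^\ast_{T'}(N\cap M_{pL};\F_p)$ is injective. Indeed, each isotropy group in $N\setminus M_{pL}$ is annihilated by a character in $L\setminus pL$. So the kernel is torsion over $H^\ast(BT';\F_p)$ by the localization theorem, while the domain is free. If $\alpha(L,b)$ were not $p$-integral, the least multiple $p^e\alpha(L,b)$ which is $p$-integral would reduce to a non-zero element of this kernel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The cohomology of $M$ is torsion free, and $M$ is rationally standard by Theorem \ref{nien}. By \cite{GS}, $n\geq12$. If $M$ is a rational sphere, then it is a homotopy sphere, so it is homeomorphic to $S^n$.

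Otherwise, let $g$ denote $z$ or $u$. By Propositions \ref{comp} and \ref{global}, $g$ is integral and $g^m[M]=\pm1$. So no power $g^i$ with $i\leq m$ is divisible, and $H^\ast(M;\Z)=\Z[g]/g^{m+1}$. In the complex case, $z$ is induced by a map $M\rightarrow\CP^m$, which is a homotopy equivalence by Whitehead's theorem. The Pontrjagin classes are given by Proposition \ref{classes}(2).

These manifolds are formal. By a theorem of Sullivan \cite[Theorem 13.1]{Su}, there are only finitely many diffeomorphism types of closed simply connected formal manifolds of dimension at least five with a given integral cohomology ring and given Pontrjagin classes.
\end{proof}

\section{Biquotients and general fixed components}\label{apps}

\subsection{Classification when $M$ is a biquotient}

\begin{proof}[Proof of Theorem \ref{biq}]
Biquotients are rationally elliptic, and $\chi(M)>0$ by Theorem \ref{nien}. So the odd Betti numbers of $M$ vanish \cite[Proposition 32.10]{FHT}, and $M$ is rationally standard by Theorem \ref{nien}. Further, $n\geq12$ by \cite{GS}. According to \cite[Theorem A]{KZ}, a simply connected biquotient of even dimension at least $12$ with singly generated rational cohomology is diffeomorphic to a compact rank one symmetric space or to one of the spaces \eqref{families}. The Cayley plane is not rationally standard. The spaces \eqref{families} have no odd degree integral cohomology, and their integral cohomology rings are not singly generated \cite[Section 3]{KZ}. So Theorem \ref{main} excludes them.
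\end{proof}

\subsection{Fixed components away from the prime 2}

\begin{proof}[Proof of Theorem \ref{fixed}]
Let $F$ be a fixed component. It is simply connected and rationally standard, so we may assume $\dim F\geq6$. Apply Lemma \ref{split} with $s=6$, and put $M'=N_{\{1,\dots,6\}}$ and $Y=N_{\{2,\dots,6\}}$. A $6$-torus acts effectively on $M'$, and $M'$ is rationally standard by Lemma \ref{std}. The inclusion $F\rightarrow M'$ is $(\dim F)$-connected. By Poincar\'e duality on $F$, it therefore suffices to show that $H^\ast(M';\F_p)$ is singly generated for each odd prime $p$, by a class of the same degree as the rational generator.

The inclusion $Y\rightarrow M'$ is $(\dim Y)$-connected. Let $e$ be the integral class dual to $Y$, and note that $\deg e<\dim Y$. By \cite[Lemma 2.2]{Wi}, $e$ induces periodicity over $\Z$ and over $\F_p$. That is, multiplication by $e$ is surjective on $H^i(M')$ for $0\leq i<\dim Y$ and injective for $0<i\leq\dim Y$.

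Suppose $M'$ is a rational sphere, so that $F$ is its only fixed component. If $e$ vanishes modulo $p$, then $M'$ is a mod $p$ sphere, as desired. Otherwise, $H^\ast(M';\F_p)$ is generated by classes of degree less than $\dim Y$. Let $\Gamma$ be the circle acting on $M'$ with weight $w_1$ and fixing $Y$. The map $Y\times B\Gamma\rightarrow M'_\Gamma$ is $(\dim Y)$-connected, so these classes lift to equivariant cohomology. Hence the fixed point set of $\Z/p\subseteq\Gamma$ has the same total mod $p$ Betti number as $M'$ \cite[Theorem VII.1.6]{Br}. Each component of this set contains $F$, so it equals $Y$. But $Y$ and $M'$ have the same mod $p$ cohomology below degree $\dim Y$, and $H^i(M';\F_p)\neq0$ for both $i=\dim Y$ and $i=\dim M'$. This is a contradiction.

Suppose $M'$ is complex or quaternionic, and apply Sections \ref{actions} and \ref{integral} to it, with generator $g$ and $F=F_b$. Since $F$ and $M'$ have the same integral cohomology in degrees at most $4$, we have $b=0$ in the quaternionic case. For the same reason, Proposition \ref{comp} shows that $g$ is the image of a class $\tilde g$ with coefficients in $\Z[\frac12]$.

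By Proposition \ref{weights}, $B$ is contained in $\{b,b\pm w_1,\dots,b\pm w_6\}$, and the fixed components outside $Y$ are those labelled $b\pm w_1$. The equivariant dual of $Y$ vanishes on them, and its value at $F$ is the product of the weights normal to $Y$. So it is $\pm\prod(g-g_{F'})^{\chi(F')}$, the product being over these components. Therefore $e=\pm g^j$ rationally, for some $j$. By periodicity, $e$ generates the integral cohomology in its degree, so $e=\pm\tilde g^j$ over $\Z[\frac12]$.

A factor of a class inducing periodicity also induces periodicity \cite[Section 2.1]{Ni}, so $\tilde g$ induces periodicity modulo $p$. Since $H^1(M';\F_p)=0$ and $\deg g$ divides $\dim M'$, periodicity and Poincar\'e duality give $H^{odd}(M';\F_p)=0$. Thus the mod $p$ and rational Betti numbers agree, and $\tilde g$ generates $H^\ast(M';\F_p)$.
\end{proof}

\end{document}
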